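\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\tO}{\widetilde O}

\title[Continuous coloring of function graphs]{Continuous coloring of bounded degree function graphs needs nearly $n^2$ colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For large $n$, we find $n$ bounded-to-one local homeomorphisms of the Cantor space whose graph has no continuous proper coloring with $n^2/\log^C n$ colors, although it has a Borel $(2n+1)$-coloring by a theorem of Chen. We also show that Linial's $O(n^2)$-coloring of oriented graphs of out-degree $n$ is optimal, up to a polylogarithmic factor, among all deterministic \textsf{LOCAL} algorithms with sublogarithmic running time, even on trees of bounded degree.
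\end{abstract}

\maketitle

\section{Introduction}

Functions $f_1,\dots,f_n:X\longrightarrow X$ \textit{generate} the graph on $X$ in which two distinct points are adjacent if some $f_i$ sends one to the other. Such a graph can always be properly colored with $2n+1$ colors. Kechris, Solecki and Todor\v{c}evi\'c~\cite{KST99} asked for a Borel coloring of this size when the $f_i$ are Borel and \textit{bounded-to-one}, that is, have fibers of bounded size. Chen recently gave one.

\begin{theorem}[\cite{Chen}]
A graph generated by $n$ bounded-to-one Borel functions has a Borel proper $(2n+1)$-coloring.
\end{theorem}

His coloring is the limit of a recoloring process. He points out that it need not be continuous, and relates this to distributed computing. This raises the following question.

\begin{question}\label{q}
Suppose that $f_1,\dots,f_n$ are continuous bounded-to-one maps of the Cantor space without fixed points. How many colors does a continuous proper coloring need? Do $2n+1$ suffice?
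\end{question}

In the \textsf{LOCAL} model, the vertices of an $N$-vertex graph have distinct identifiers, and a deterministic $T$-round algorithm computes the color of a vertex from the ball of radius $T$ around it. See~\cite{Ber23} for its connection with continuous colorings. Given an orientation of out-degree $n$, Linial's color reduction~\cite{Lin92} finds an $O(n^2)$-coloring in $O(\log^*N)$ rounds; see also~\cite{BE10}. It inspects only out-neighbors, so it also gives the upper bound $O(n^2)$ in Question~\ref{q}. Superlinear lower bounds for color reduction are known for one round~\cite{KW06} and, in a weaker model, for a limited number of rounds~\cite{HKMS16}. They are stated in terms of the maximum degree $\Delta$, for which $\Delta+1$ colors are reached after enough rounds. We know of no published lower bound above $2n+1$ in terms of the out-degree, either in Question~\ref{q} or for $O(\log^*N)$-round algorithms.

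In other settings the quadratic bound can be beaten even for arbitrary Borel functions. Measurably, $2n+1$ colors suffice~\cite{PG26,BHSW26}. If the Borel chromatic number is finite, it is $O(n^{3/2})$~\cite{Wang}. We show that for continuous colorings and for local algorithms the true exponent is $2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every large $n$ there is $D$ for which the following hold, with $q=\lfloor n^2/\log^Cn\rfloor$.
\begin{enumerate}
\item[(a)] There are $n$ local homeomorphisms of the Cantor space, each at most $D$-to-$1$ and without fixed points, whose graph has no continuous proper $q$-coloring.
\item[(b)] Every deterministic \textsf{LOCAL} algorithm that properly $q$-colors all oriented $N$-vertex trees of out-degree at most $n$ and in-degree at most $D$ takes $\Omega_n(\log N)$ rounds.
\end{enumerate}
\end{theorem}

The round bound in (b) is sharp, since trees can be $3$-colored in $O(\log N)$ rounds~\cite{BE10}.

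To prove the theorem we reveal a random tree layer by layer, and steer each out-neighbor of a vertex towards the colors which that vertex is likely to receive. If all $n$ out-neighbors miss, the steering must have cost almost $\log n$ units of information. But a vertex and its out-neighbors run the same algorithm, and symmetry limits the cost to $\frac12\log q$. The steering is modeled on the lower bound for coin flipping (Kitaev; see~\cite{ABDR04}), and the symmetry is the conservation law for directed information~\cite{MM05}. Most of the work goes into showing that the two ends of an edge gain nothing from seeing each other. For this we use subsampling in the spirit of Maurey's empirical method.

\section{Proof of Theorem~\ref{thm:main}}

A \textit{port tree} is a tree in which every vertex has $n$ out-ports, $D$ in-ports and a label in $[N]$. Every port is used by exactly one edge, and every edge joins an out-port to an in-port. We call the out-neighbors of a vertex its \textit{children}. The \textit{$t$-view} $x^t$ of a vertex $x$ is the isomorphism type of its ball of radius $t$, with all labels and both port numbers of each edge. The view $x^{-1}$ is empty.

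\begin{proposition}\label{prop}
For every large $n$ there are $D$ and $C_1$ with the following property. If $T\ge1$, $N\ge C_1^T$, and $\chi$ maps $T$-views to $[q]$, then in some $(T+1)$-view with pairwise distinct labels the root $x$ has a child $y$ with $\chi(x^T)=\chi(y^T)$.
\end{proposition}

\begin{proof}[Deduction of Theorem~\ref{thm:main}]
(b) A $(T+1)$-view with distinct labels extends to an $N$-vertex input by attaching a path at a leaf. So an algorithm with fewer than $T$ rounds contradicts the proposition if $N\ge C_1^T$.

(a) Let $X$ be the Cantor space of rooted port trees whose labels form a proper $(n+D+1)$-coloring. Let $f_i$ move the root along out-port $i$. This is a local homeomorphism without fixed points, and it is at most $D$-to-$1$. By compactness, a continuous proper $q$-coloring of $X$ depends only on the $R$-view, for some $R$. From distinct labels in $[N]$ one can compute a proper $(n+D+1)$-coloring in $O_n(\log^*N)$ rounds~\cite{Lin92}. Composing the two contradicts the proposition for large $N$.
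\end{proof}

From now on, suppose that $\chi$ is a counterexample to Proposition~\ref{prop}. Put
\[
k=\lceil\log^{C_0}n\rceil,\qquad \theta=n/k^6,\qquad \eta=q^{-5},\qquad C=15C_0.
\]
Then $k\sqrt q\le\theta\le n\le q$. We write $\tO(z)$ for $z\log^{O(1)}n$, with an exponent that does not depend on $C_0$, and take $C_0$ so large that $\tO(1/k)=o(1)$. Vectors are indexed by colors, and their products, quotients and minima are taken coordinatewise. We write $\KL$ for relative entropy and $H(\nu,\nu')=\sum_o(\sqrt{\nu(o)}-\sqrt{\nu'(o)})^2$.

We use two elementary facts. First, suppose that $\E e^{Z_a}\le1$ for all $a$ in a finite set and that $\sum_ae^{-b_a}\le1$. By Jensen's inequality, every random index $a^*$ satisfies
\begin{equation}\label{select}
\E Z_{a^*}\le\E b_{a^*}.
\end{equation}
Second, for vectors $u\ge0$ and $\rho>0$ let
\[
F_u(\rho)=\sum_cu(c)\rho(c)\log\frac{\rho(c)}{\langle u,\rho\rangle},\qquad F_0=0.
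\]
Both $F_u$ and $F_{u+v}-F_u-F_v$ are convex in $\rho$, by the joint convexity of $a\log(a/b)$. Let $\rho$ be a function of an outcome with law $\nu$, let $\bar\rho$ be its mean, and let $\nu_c=\nu\rho(c)/\bar\rho(c)$. Then
\begin{equation}\label{gamma}
\E_\nu F_u(\rho)-F_u(\bar\rho)=\Gamma(u\bar\rho),\qquad\text{where}\quad
\Gamma(v)=\min_\lambda\sum_cv(c)\KL(\nu_c\|\lambda).
\end{equation}
Indeed, the minimum is attained at the mixture of the $\nu_c$ with weights proportional to $v(c)$. The function $\Gamma$ is nondecreasing, concave and homogeneous.

\subsection{A random tree}

For $t\ge1$, the view $x^t$ arises from $x^{t-1}$ by adding, for each port $e$ of $x$, the layer $x_{t,e}$ at distance $t$ behind $e$. Let $y$ be the neighbor behind $e$, attached through its port $e'$. We call $o^t=x_{t+1,e}$ the \textit{$t$-th move of $y$}. For $t=0$ it consists of $e'$ and the label of $y$. For $t\ge1$ it is the tuple $(y_{t,e''})_{e''\ne e'}$. Note that $x^t$ determines $y^{t-1}$ and $y_{t,e'}$, so $x^t$ and $o^t$ determine $y^t$.

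A \textit{forecast} assigns to every $t$-view, $-1\le t\le T$, a probability vector $p(x^t)$ with all entries at least $\eta$. Put $\rho(x^t)=p(x^t)/p(x^{-1})\in[\eta,1/\eta]^q$. Given a forecast, we define laws $\kappa_{t+1,e}(\cdot\mid x^t)$ for $x_{t+1,e}$ by recursion on $t=0,\dots,T$.

The \textit{natural law} $\nu^t$ of the move $o^t$ is uniform for $t=0$, and is $\prod_{e''\ne e'}\kappa_{t,e''}(\cdot\mid y^{t-1})$ for $t\ge1$. If $e$ is an in-port, let $\kappa_{t+1,e}=\nu^t$. If $e$ is an out-port, write $p^t=p(x^t)$ and $\rho^t=\rho(y^t)$, regard $\rho^t$ as a function of the move, and put
\begin{gather*}
\bar\rho^t=\E_{\nu^t}\rho^t,\qquad \nu^t_c=\nu^t\rho^t(c)/\bar\rho^t(c),\qquad m^t=\min(M^{t-1},\theta),\qquad A^t=\langle p^t,m^t\rangle,\\
\kappa_{t+1,e}=\lambda^t=\frac1{A^t}\sum_cp^t(c)m^t(c)\nu^t_c,\qquad
M^t(c)=\prod_{r=0}^t\frac{\nu^r_c(o^r)}{\lambda^r(o^r)},\qquad
w^t=\prod_{r=0}^t\frac{\nu^r(o^r)}{\lambda^r(o^r)}.
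\end{gather*}
Empty products equal $1$. A subscript $i$ will refer to the child behind out-port $i$.

Let $\PP$ be the law of $x^{T+1}$ in which the root label is uniform and, given $x^t$, the layers $x_{t+1,e}$ are independent with laws $\kappa_{t+1,e}$. Let $\mu$ be the law of $x^T$. Given $x^{T+1}$, let $c^*$ take each value other than $\chi(x^T)$ with probability $\eta$, and the value $\chi(x^T)$ otherwise.

All these laws have full support and depend continuously on the forecast. The conditional laws of $c^*$ given $x^t$ form a new forecast. By Brouwer's theorem we may therefore fix a forecast with
\begin{equation}\label{fixed}
p(x^t)(c)=\PP(c^*=c\mid x^t)\qquad(-1\le t\le T).
\end{equation}
Thus $\rho(x^t)$ is a martingale under $\mu$. Also $\E z(c^*)=\E\langle p^t,z\rangle$ for every vector $z$ determined by $x^t$.

Let $\PP_i$ be obtained from $\PP$ by using $\nu^t$ in place of $\lambda^t$ at out-port $i$ of the root. On $t$-views, its density with respect to $\PP$ is $w_i^{t-1}$.

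\begin{lemma}\label{edge}
\textup{(a)} Choose $i$ uniformly and sample from $\PP_i$. Let $y$ be child $i$, attached through its in-port $j$. Then $j$ is uniform, $y^T$ has law $\mu$, and the two are independent.

\textup{(b)} If $C_1$ is large in terms of $n$ and $D$, the labels of $x^{T+1}$ are distinct with $\PP$-probability at least $1-q^{-2}$.
\end{lemma}

\begin{proof}
(a) Join $x$ to $y$ through uniform ports $i,j$ and give them uniform labels. For $t=1,2,\dots$, draw all $x_{t,e}$ with $e\ne i$ and all $y_{t,e}$ with $e\ne j$ independently, from $\kappa_{t,e}(\cdot\mid x^{t-1})$ and $\kappa_{t,e}(\cdot\mid y^{t-1})$. Each endpoint sees the moves of the other arrive with their natural laws. So given $i$ the view of $x$ has law $\PP_i$, and given $j$ the view of $y$ has law $\mu$.

(b) Unfold the recursion. Given $x^t$, the density of the next layer with respect to the uniform law is a product of ratios $\lambda/\nu\in[\eta^2,\eta^{-2}]$, one for each edge directed away from the root. A new label affects only the ratios on its path to the root. So it takes any given value with probability at most $\eta^{-4(T+1)}/N$, conditionally on everything else revealed up to that layer. Take a union bound over pairs of vertices.
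\end{proof}

\subsection{The information bound}

For $u\ge0$ let $I_t(u)=\E_\mu[F_u(\rho(y^t))-F_u(\rho(y^{t-1}))]$. By~\eqref{gamma}, $I_t$ is nondecreasing, concave and homogeneous. For a probability vector $u$ it is the conditional mutual information $I(c;Y^t\mid Y^{t-1})$, where $c$ has law $u$ and $Y$ has the law of $x^T$ given $c^*=c$.

In particular $\sum_tI_t(\mathbf1)\le q\log q$. So we can split $\{0,\dots,T\}$ into at most $q^9$ intervals, called \textit{blocks}, each of which is a singleton or has $\sum_t I_t(\mathbf1)\le q^{-7}$. For a sequence of vectors $u=(u^0,\dots,u^T)$, let $\var(u)=\|u^0\|_1+\sum_{t\ge1}\|u^t-u^{t-1}\|_1$.

\begin{lemma}\label{info}
There is a sequence $\tilde p$, determined by $x^T$ and constant on blocks, such that $p^t\le\tilde p^t\le2$, $\E\var(\tilde p)=\tO(k)$, and $\E\sum_tI_t(\tilde p^t)\le\frac12\log q+o(1)$.
\end{lemma}

\begin{proof}
Let $X,Y$ be conditionally independent copies of $x^T$ given $c^*$. By conditional independence and symmetry,
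\[
\E I_t(p^t)=I(c^*;Y^t\mid X^t,Y^{t-1})\le I(c^*;Y^t\mid X^{t-1},Y^{t-1})=I(c^*;X^t\mid X^{t-1},Y^{t-1}).
\]
By the chain rule, the second and fourth expressions, added and summed over $t$, give $I(c^*;X,Y)\le\log q$. Hence $\E\sum_tI_t(p^t)\le\frac12\log q$.

For each color $c$, keep a record $a$, initially $p(x^{-1})(c)$. Reset it to $b=p^t(c)$ whenever $b/a$ or $a/b$ exceeds $1+1/k$. Let $\hat p^t(c)$ be $1+1/k$ times the record at time $t$, so that $p^t\le\hat p^t\le(1+1/k)^2p^t$. At a reset, $|b-a|\le O(k)\,(b\log(b/a)-b+a)$. By optional stopping, the expected sum of $b\log(b/a)-b+a$ over all resets and colors is at most $\log q$. Thus $\E\var(\hat p)=O(k\log q)$. Each reset has size at least $\eta/k$, so the expected number of resets is at most $q^6$.

Let $\tilde p^t$ be the maximum of $\hat p$ over the block of $t$. This does not increase the variation. It changes $\hat p$ only on non-singleton blocks containing a reset, and each such block contributes at most $2q^{-7}$ to $\sum_tI_t(\tilde p^t)$.
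\end{proof}

\subsection{A child does not notice the root}

A \textit{test} $\sigma$ is a sequence $u$, or a pair $(u,v)$ of sequences, of vectors in $\{0,\dots,q^{15}\}^q$ that are constant on blocks. Its size $|\sigma|$ is $\var(u)$ or $\var(u)+\var(v)$. It defines convex functions $F^t=F_{u^t}$ or $F^t=F_{u^t+v^t}-F_{u^t}-F_{v^t}$, respectively. For a view $y^T$, with $\rho^t=\rho(y^t)$, put
\[
g^t=F^t(\rho^t)-F^t(\rho^{t-1})-\langle\nabla F^t(\rho^{t-1}),\rho^t-\rho^{t-1}\rangle\ge0,\qquad G_\sigma=\sum_tg^t.
\]
Then $\E_\mu G_\sigma$ equals $\sum_tI_t(u^t)$ or $\sum_t[I_t(u^t+v^t)-I_t(u^t)-I_t(v^t)]$, respectively. For a function $G$ of $y^T$ and $t\ge1$, let
\[
\Delta_{t,j}G=\E_\mu[G\mid y^{t-1},y_{t,j}]-\E_\mu[G\mid y^{t-1}],\qquad\text{and let }\Delta_{0,j}G=0.
\]

Consider a child attached through its in-port $j$. Put $\mathcal E^t_\sigma=\sum_{r\le t}\Delta_{r,j}G_\sigma$ and $\Pi^t=\prod_{r=0}^t\bar\rho^r/\rho^{r-1}$. From the definitions,
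\begin{equation}\label{M}
M^t=w^t\rho^t/\Pi^t,\qquad M^{t-1}=w^{t-1}\bar\rho^t/\Pi^t.
\end{equation}
Let $h^t(c)=H(\nu^t_c,\nu^t)$. Call round $t$ \textit{bad} for this child if, for some color $c$ or test $\sigma$,
\[
|\mathcal E^t_\sigma|>1/k,\qquad\text{or}\qquad|\Pi^t(c)-1|>1/k,\qquad\text{or}\qquad\sum_{r\le t}h^r(c)>100\log q.
\]
Let $s$ be the first $t\le T$ that is bad or has $w^{t-1}<q^{-7}$, and let $s=T+1$ if there is none. The rounds $t<s$ are \textit{active}. Whether $t$ is active is determined by $x^t$, and in active rounds $q^{-13}\le m^t\le\theta$. The child \textit{fails} if $s\le T$ and $w^{s-1}\ge q^{-7}$.

\begin{lemma}\label{hide}
If $D$ is large in terms of $n$ alone, the expected number of children that fail is at most $nq^{-2}$.
\end{lemma}

\begin{proof}
Changing measure at time $s$, child $i$ fails with probability at most $q^7\,\PP_i(\text{it has a bad round})$. By Lemma~\ref{edge}(a), it suffices to show that a bad round occurs with probability at most $q^{-9}$ when $y^T\sim\mu$ and $j$ is independent and uniform.

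The layers $y_{t,e}$ are independent given $y^{t-1}$. So the $\Delta_{t,j}G$ are projections of $G$ onto pairwise orthogonal subspaces, and for uniform $j$ we have $\E\sum_t(\Delta_{t,j}G)^2\le\E_\mu G^2/D$. For fixed $j$ they are martingale differences.

The number of tests is bounded in terms of $n$. So is $\E_\mu G_\sigma^2$, by Burkholder's inequality, because $g^t\le O_n(\|\rho^t-\rho^{t-1}\|^2)$ and $\rho^t$ is a martingale in $[\eta,1/\eta]^q$. By Doob's inequality, the probability of the first kind of bad round tends to $0$ as $D\to\infty$, uniformly in $T,N,\chi$. The same holds for the second kind, because $\Pi^t(c)=\prod_{r\le t}(1+z_r)$, where the martingale differences $z_r=\Delta_{r,j}\rho^T(c)/\rho^{r-1}(c)$ satisfy $\E\sum z_r^2\le\eta^{-4}/D$.

Finally, $\prod_t\sqrt{\nu_c^t(o^t)/\nu^t(o^t)}\,/(1-h^t(c)/2)$ has mean $1$. It is at least $\sqrt{\eta/2}\exp(\frac12\sum_th^t(c))$ when $\Pi^T(c)\le2$. Markov's inequality now handles the third kind.
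\end{proof}

Fix such a $D$, and then $C_1$. For each child and test put
\[
R(\sigma)=\sum_{t<s}w^{t-1}\bigl(\E_{\nu^t}F^t(\rho^t)-F^t(\bar\rho^t)\bigr).
\]
All terms are nonnegative. In the next lemma, the test may depend on the whole tree.

\begin{lemma}\label{tests}
For every $\beta>0$ and every random test $\sigma$,
\[
\E\sum_i\beta^{-1}\log(1+\beta R_i(\sigma))\le n\,\E[\E_\mu G_\sigma]+n/k+11\beta^{-1}(\E|\sigma|+1)\log q.
\]
\end{lemma}

\begin{proof}
First fix $\sigma$. For a child, let $V^t=\E_\mu[\sum_{r>t}g^r\mid y^t]$ and
\[
S^t=\sum_{r\le t}w^{r-1}\E_{\nu^r}g^r+w^t\,(V^t-\mathcal E^t_\sigma+1/k)\qquad(-1\le t<s),
\]
and keep $S^t$ constant afterwards. Since $\E_{\nu^t}[g^t+V^t]=V^{t-1}+\Delta_{t,j}G_\sigma$, we have $\E[S^t\mid x^t]=S^{t-1}$. Also $S^t\ge0$, and $S^T\ge R(\sigma)$, because $\E_{\nu^t}g^t\ge\E_{\nu^t}F^t(\rho^t)-F^t(\bar\rho^t)$ by convexity.

The children move independently given $x^t$, so $\prod_i(1+\beta S_i^t)$ is a martingale. Hence
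\[
\E\prod_i(1+\beta R_i(\sigma))\le\exp\bigl(\beta n(\E_\mu G_\sigma+1/k)\bigr).
\]
A test of size $a$ is described by $a$ unit changes, so there are at most $2(4q^{10})^a$ such tests. Apply~\eqref{select} with $b_\sigma=11(|\sigma|+1)\log q$.
\end{proof}

\subsection{The loss is large}

Let $\psi(z)=z\log(\theta/z)+z$ for $z\le\theta$, and $\psi(z)=\theta$ for $z\ge\theta$. This function is nondecreasing and concave. Since $\E[M^t\mid x^t]=M^{t-1}$, the \textit{loss}
\[
\ell^t(c)=\psi(M^{t-1}(c))-\E[\psi(M^t(c))\mid x^t]
\]
is nonnegative. We will obtain contradictory bounds on
\[
\Lambda=\E\sum_i\sum_{t<s_i}\ell_i^t(c^*)=\E\sum_i\sum_{t<s_i}\langle p^t,\ell^t_i\rangle.
\]

\begin{lemma}\label{large}
$\Lambda\ge n(\log\theta-O(1))$.
\end{lemma}

\begin{proof}
Fix $c$ and let $\xi^t=\psi(M^t(c))-\psi(M^{t-1}(c))+\ell^t(c)$. Given $x^t$, it has mean $0$, and $|\xi^t|\le\theta$. The function $\psi^2+2\theta\psi$ is concave, since $\log^2z\le z$ for $z\ge1$. Thus $\E[\psi(M^t(c))^2\mid x^t]\le\psi(M^{t-1}(c))^2+2\theta\ell^t(c)$, and the conditional variance of $\xi^t$ is at most $4\theta\ell^t(c)$.

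Put $\beta=1/(k\theta)$. Using $e^z\le1+z+z^2$ for $|z|\le1$ and the independence of the moves, we see that $Z_c=-\beta\sum_i\sum_{t<s_i}(\xi_i^t+4\ell_i^t(c)/k)$ satisfies $\E e^{Z_c}\le1$. By~\eqref{select}, $\E Z_{c^*}\le\log q$. That is,
\[
(1+4/k)\Lambda\ge n\psi(1)-\E\sum_i\psi\bigl(M_i^{s_i-1}(c^*)\bigr)-k\theta\log q.
\]

It remains to show that the middle term is $O(n)$. Failing children contribute at most $\theta nq^{-2}$. Any other child with $s\le T$ has $M^{s-1}\le2q^{-2}$ by~\eqref{M}, and $\psi(2q^{-2})=o(1)$.

Outside an event of probability $O(q^{-2})$, the labels are distinct, $c^*=\chi(x^T)$, and $p(x^{-1})(c^*)\ge q^{-3}$. Then every child has $\chi(y^T)\ne c^*$, by our assumption on $\chi$, so $\rho^T(c^*)\le\eta q^3=q^{-2}$. If $s=T+1$, this gives $M^T(c^*)\le2q^{-2}w^T$. Since $\E w^T=1$, Jensen's inequality bounds the contribution of these children by $n\psi(2q^{-2})$.
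\end{proof}

\subsection{Estimates for the loss}

For each child, put $L^t=\sum_cp^t(c)m^t(c)h^t(c)$, and let $\Gamma^t$ be the function in~\eqref{gamma} for the laws $\nu^t_c$. We first show that the loss in one round can be read off from a random sample of colors.

\begin{lemma}\label{step}
Fix $x^t$ and a child for which $t$ is active.

\textup{(a)} $\langle p^t,\ell^t\rangle=\tO(L^t)$.

\textup{(b)} Let $k\theta\le KA^t<2k\theta$, and let the $v(c)$ be independent Poisson variables with means $Kp^t(c)$. Then $\langle p^t,\ell^t\rangle\le K^{-1}\E\,\Gamma^t(vm^t)+\tO(L^t/k)$.
\end{lemma}

\begin{proof}
Drop the superscripts. Let $\alpha=pm/A$ be the weights of the mixture $\lambda$. Define $f_c$ by $f_c(1)=f_c'(1)=0$ and $f_c''(z)=z^{-1}\mathbf1[z<\theta/m(c)]$, and let
\[
d_c(\lambda')=\sum_o\lambda'(o)f_c\bigl(\nu_c(o)/\lambda'(o)\bigr).
\]
This is convex in $\lambda'$. If $M^{t-1}(c)\le\theta$, Taylor's formula gives $\ell(c)=m(c)d_c(\lambda)$. Otherwise $\ell(c)\le m(c)d_c(\lambda)$, because replacing $M^{t-1}(c)$ by $\theta$ can only increase the loss.

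We have $f_c(z)\le O(1+\log(\theta/m(c)))(\sqrt z-1)^2$, so $d_c(\lambda')=\tO(H(\nu_c,\lambda'))$. If $\lambda'$ is a mixture of the $\nu_{c'}$ with weights at most $2\alpha$, then $H(\nu_c,\lambda')\le2h(c)+4L/A$, by the triangle inequality for $\sqrt H$ and the convexity of $H$. So for any such mixtures $\lambda'_c$,
\begin{equation}\label{mix}
\sum_cp(c)m(c)d_c(\lambda'_c)=\tO(L).
\end{equation}
This proves (a).

For (b), let $\lambda_v$ be the mixture with weights proportional to $vm$, and let $e_c$ be the unit vector at $c$. The Poisson identity $\E[v(c)\phi(v)]=Kp(c)\E\phi(v+e_c)$ and the convexity of $\KL$ give
\[
K^{-1}\E\,\Gamma(vm)\ge\sum_cp(c)m(c)\KL(\nu_c\,\|\,\E\lambda_{v+e_c}).
\]
Let $Z=\langle v,m\rangle$. The same identity gives
\[
\E\lambda_{v+e_c}=\E\Bigl[\frac{m(c)}{Z+m(c)}\Bigr]\nu_c+\sum_{c'}\E\Bigl[\frac{Kp(c')m(c')}{Z+m(c)+m(c')}\Bigr]\nu_{c'}.
\]
The variable $Z$ has mean $KA\ge k\theta$ and variance at most $\theta KA$, and $\PP(Z\le KA/2)\le e^{-k/8}$. Expanding to second order about the mean, $\E[1/(Z+z)]=(1+O(1/k))/(KA)$ for $q^{-13}\le z\le2\theta$. Therefore
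\[
\E\lambda_{v+e_c}=\gamma\nu_c+(1-\gamma)\lambda_c,
\]
where $\gamma\le2m(c)/(k\theta)$, and $\lambda_c$ is a mixture with weights between $(1-\varepsilon)\alpha$ and $(1+\varepsilon)\alpha$, for some $\varepsilon=O(1/k)$.

The function $z\log(z/(\gamma z+1-\gamma))$ vanishes at $1$. Its second derivative is $(1-\gamma)^2z^{-1}(\gamma z+1-\gamma)^{-2}$, which is at least $(1-O(1/k))f_c''(z)$. Hence
\[
\KL(\nu_c\,\|\,\E\lambda_{v+e_c})\ge(1-O(1/k))\,d_c(\lambda_c).
\]
Finally, $\lambda=(1-\varepsilon)\lambda_c+\varepsilon\lambda'_c$ for a mixture $\lambda'_c$ with weights at most $2\alpha$. So $d_c(\lambda)\le d_c(\lambda_c)+\varepsilon d_c(\lambda'_c)$. Sum with weights $p(c)m(c)$ and use~\eqref{mix}.
\end{proof}

\begin{lemma}\label{tail}
Let $\tau_i\le s_i$ be stopping times for the sequence $(x^t)$. Then
\[
\E\sum_i\sum_{\tau_i\le t<s_i}L_i^t=\tO\Bigl(\theta+\E\sum_{i:\,\tau_i<s_i}A_i^{\tau_i}\Bigr).
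\]
\end{lemma}

\begin{proof}
By~\eqref{fixed} and the definition of a bad round, the left side is at most
\[
100\log q\cdot\E\sum_i\max_{\tau_i\le t<s_i}m_i^t(c^*).
\]
Fix $c$ and $z\le\theta$. Let $Y_c$ count the $i$ such that $m^t_i(c)\ge z$ for some $\tau_i\le t<s_i$, and let $Y'_c=\sum_{\tau_i<s_i}m_i^{\tau_i}(c)/z$.

Give child $i$ a factor that is initially $1$. If $\tau_i<s_i$, then from time $\tau_i$ on let it be $(1+\min(M_i^{t-1}(c)/z,1))\exp(-m_i^{\tau_i}(c)/z)$, frozen as soon as $M_i^{t-1}(c)\ge z$. The change at time $\tau_i$ is not an increase, and the moves are conditionally independent. So the product of these factors is a supermartingale, and $\E[2^{Y_c}e^{-Y_c'}]\le1$. By~\eqref{select} and~\eqref{fixed},
\[
z\,\E Y_{c^*}\log2\le z\log q+\E\sum_{\tau_i<s_i}A_i^{\tau_i}.
\]
Sum over the $O(\log q)$ values $z=\theta,\theta/2,\theta/4,\dots$ exceeding $q^{-13}/2$.
\end{proof}

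\subsection{The loss is small}

\begin{lemma}\label{small}
$\Lambda\le\frac n2\log q+o(n)$.
\end{lemma}

\begin{proof}
Lemma~\ref{tail}, with all stopping times zero, gives
\begin{equation}\label{total}
\E\sum_i\sum_{t<s_i}L_i^t=\tO(n).
\end{equation}
Let $\tau_i$ be the first active $t$ with $\sum_{r\le t}L_i^r>kA_i^t$, or $s_i$ if there is none. By~\eqref{total}, $\E\sum_{\tau_i<s_i}A_i^{\tau_i}=\tO(n/k)$. By Lemmas~\ref{tail} and~\ref{step}(a), the rounds $t\ge\tau_i$ contribute $\tO(n/k)=o(n)$ to $\Lambda$.

Let $K_*$ be the largest power of two not exceeding $q^{14}$. Below, $K$ and $a$ range over the powers of two in $[1,K_*]$. The remaining rounds of child $i$ are partitioned into the sets
\[
\mathcal T_{i,K}=\{t<\tau_i:\ k\theta\le KA_i^t<2k\theta\}.
\]
Let $L_{i,K}$ and $R_{i,K}(\sigma)$ be the parts of $\sum_tL_i^t$ and $R_i(\sigma)$ that come from $\mathcal T_{i,K}$. The choice of $\tau_i$ gives $KL_{i,K}\le2k^2\theta$.

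\smallskip
\noindent\textit{Sampling.}
Take $K_*$ Poisson processes of unit intensity on $[q]\times[0,2]$, independent of each other and of the tree. For $J\subseteq[K_*]$, let $u_J^t(c)$ count the points in $\{c\}\times[0,\tilde p^t(c)]$ of the processes indexed by $J$. Define $v_J^t\le u_J^t$ in the same way with $p^t$ in place of $\tilde p^t$. Put
\[
U_{i,K}=\sum_{t\in\mathcal T_{i,K}}\Gamma_i^t\bigl(v^t_{[K]}m_i^t\bigr).
\]
Since $\nu_c^t/\nu^t\le\eta^{-2}$, we have $\KL(\nu^t_c\|\nu^t)=\tO(h^t(c))$. So $U_{i,K}$ is at most $\tO(1)$ times $\sum_{t\in\mathcal T_{i,K}}\langle v^t_{[K]},m_i^th_i^t\rangle$. Given the tree, the latter is a sum over Poisson points, each contributing at most $100\,\theta\log q$, and its mean is $KL_{i,K}\le2k^2\theta$. Hence $\E U_{i,K}^2=\tO(k^2\theta K\,\E L_{i,K})$.

Let $B=k^3\theta$. Using $U\le\min(U,B)+U^2/B$, Lemma~\ref{step}(b) and~\eqref{total}, we obtain
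\begin{equation}\label{sampled}
\Lambda\le\sum_{i,K}K^{-1}\E\min(U_{i,K},B)+o(n).
\end{equation}

\smallskip
\noindent\textit{Halving the samples.}
For a dyadic interval $J\subseteq[K_*]$, let $\sigma_J=u_J$ if $J$ is a singleton, and $\sigma_J=(u_{J'},u_{J''})$ if $J$ has halves $J',J''$. This is a test unless some entry exceeds $q^{15}$, which has probability at most $e^{-q}$. The definitions of $R$ and $G$ make sense in either case.

The functions $F^t$ belonging to the dyadic $J\subseteq[K]$ add up to $F_{u^t_{[K]}}$. By~\eqref{gamma} and~\eqref{M},
\[
\sum_{J\subseteq[K]}R_{i,K}(\sigma_J)=\sum_{t\in\mathcal T_{i,K}}\Gamma_i^t\bigl(u^t_{[K]}M_i^{t-1}\Pi_i^t\bigr)\ge(1-1/k)U_{i,K}.
\]
The function $\min(\cdot,B)$ is subadditive. Given the tree, the $K/a$ intervals of length $a$ yield identically distributed terms. Thus
\[
(1-1/k)K^{-1}\E\min(U_{i,K},B)\le\sum_aa^{-1}\E\min\bigl(R_{i,K}(\sigma_{[a]}),B\bigr).
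\]
There are at most $21\log q$ values of $K$. With $B'=21B\log q$ and $\beta=1/(kB')$ we therefore have
\[
\sum_K\min(R_{i,K}(\sigma),B)\le\min(R_i(\sigma),B')\le(1+1/k)\beta^{-1}\log(1+\beta R_i(\sigma)).
\]
When $\sigma_{[a]}$ is not a test, we use the bound $B'$ instead and replace $\sigma_{[a]}$ by the zero test. This costs $O(nB'e^{-q})$ in total. Now~\eqref{sampled} and Lemma~\ref{tests} give
\[
\Lambda\le(1+O(1/k))\sum_a\frac1a\Bigl(n\,\E[\E_\mu G_{\sigma_{[a]}}]+\frac nk+\tO(k^4\theta)\,(\E|\sigma_{[a]}|+1)\Bigr)+o(n).
\]

By Lemma~\ref{info}, $\E|\sigma_{[a]}|=a\,\E\var(\tilde p)=\tO(ak)$. So the second and third terms contribute $\tO(n/k+k^5\theta)=o(n)$. The first terms telescope, and the concavity of $I_t$ and Lemma~\ref{info} give
\[
\sum_a\frac1a\,\E[\E_\mu G_{\sigma_{[a]}}]=\frac1{K_*}\E\sum_tI_t\bigl(u^t_{[K_*]}\bigr)\le\E\sum_tI_t(\tilde p^t)\le\frac12\log q+o(1).\qedhere
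\]
\end{proof}

Lemmas~\ref{large} and~\ref{small} show that $\theta=O(\sqrt q)$. Since $\theta\ge k\sqrt q$, this is impossible for large $n$. Proposition~\ref{prop}, and with it Theorem~\ref{thm:main}, follows.\qed

\medskip
We close with what remains open. We have not optimized the power of $\log n$, and we do not know whether the answer to Question~\ref{q} is $\Theta(n^2)$. The in-degree $D$ supplied by Lemma~\ref{hide} is very large, while greedy coloring only forces $D\ge q-n$. Finally, the fixed point~\eqref{fixed} relies on the color being determined at a finite radius. So the argument does not decide whether Wang's bound $O(n^{3/2})$ for arbitrary Borel functions is optimal.

\section*{AI Disclosure}

The proof was found, and this article was written, by an AI system.

\end{document}
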